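\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dv}{\operatorname{div}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainth}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Periodic points and multipliers in any characteristic]{Counting periodic points and rigidity of multipliers of rational functions in any characteristic}
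\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $f$ be a separable rational function of degree $d>1$ over an algebraically closed field of positive characteristic. Unless $f$ is dynamically affine, we bound the multiplicities of almost all roots of $f^n=g$, and show that $f^n$ has $\kappa_nd^n+O(d^{3n/4})$ distinct fixed points, where $\kappa_n>0$ is periodic in $n$. If $f$ has no semi-invariant differential form, then $\kappa_n=1$. We deduce McMullen's rigidity theorem in every characteristic, wild ramification included: the multipliers determine a separable map without semi-invariant forms up to finitely many conjugacy classes.
\end{abstract}

\subjclass[2020]{Primary 37P05; Secondary 37P25, 37P45, 37P50}
\keywords{periodic points, positive characteristic, equidistribution, moving targets, Artin--Mazur zeta function, multiplier spectrum}

\maketitle

\section{Introduction}\label{sec:intro}

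Let $K$ be an algebraically closed field of characteristic $p\ge0$, and let $f\in K(z)$ have degree $d>1$. For $g\in K(z)$ other than the iterate $f^n$, the roots of $f^n=g$ form an effective divisor $[f^n=g]$ of degree $d^n+\deg g$ on $\bP^1=\bP^1(K)$. If $K$ is complete for a non-trivial non-archimedean absolute value, then $f$ has an equilibrium measure $\mu_f$ on the Berkovich projective line $\sP^1$. For non-constant $g$, the convergence
\begin{gather}
 \lim_{n\to\infty}\frac{[f^n=g]}{d^n+\deg g}=\mu_f\quad\text{weakly on }\sP^1\label{eq:equi}
\end{gather}
was proved by Favre--Rivera-Letelier \cite[Th\'eor\`eme B]{FR} when $p=0$. Okuyama \cite[Theorem 2]{Oku} proved it for every $p$ when $f$ has no potentially good reductions, or equivalently, when $\mu_f$ has no atoms.

In \eqref{eq:equi} the roots are weighted by their multiplicities. For periodic points and $p=0$ this is harmless. By Fatou's theorem there are only finitely many parabolic cycles, so the set $\Fix(f^n)$ of fixed points of $f^n$ has $d^n+O(1)$ elements (cf.\ \cite{Hinkkanen}). Over $\Fpbar$, on the other hand, every non-zero multiplier is a root of unity, and for $f(z)=z+z^p$ we have $\#\Fix(f^n)=2$ whenever $n$ is a power of $p$.

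This example is {\itshape dynamically affine} \cite[\S6.8]{Silverman}. This means that $f$ is induced on an open subset $G/\Gamma$ of $\bP^1$ by an affine self-map (an endomorphism followed by a translation) of $G$, where $G$ is $\bG_a$, $\bG_m$ or an elliptic curve, and $\Gamma$ is a finite group of automorphisms of $G$. When $G$ is elliptic, $f$ is a {\itshape Latt\`es map}. The periodic points of dynamically affine maps were counted by Bridy \cite{Bridy} and by Byszewski--Cornelissen--Houben \cite{BCH}. Both papers leave the other maps open, and single out $z^2+1$ for $p\ge5$. As far as we know, even the order of magnitude of $\#\Fix(f^n)$ was unknown for this polynomial.

Our aim is to control the multiplicities for all those other maps, and to apply this to the rigidity of multipliers.

\subsection{An {\itshape a priori} bound of multiplicities}

We call $g\in K(z)$ {\itshape separable} if $g'\ne0$. If $f$ is inseparable, then all fixed points of $f^n$ are simple, so we consider separable $f$. As in Buium \cite{Buium}, a {\itshape semi-invariant form} of $f$ is $\omega=\psi(z)(dz)^k$, with $\psi\in K(z)^*$ and $k\ne0$, such that $f^*\omega=c\,\omega$ for some $c\in K^*$. Few maps have one. They are the Latt\`es maps and the cyclic quotients of maps $cz+h(z)^p$ and $z^eh(z)^p$ which appear in Lemma \ref{th:forms}. If $f$ is {\itshape tamely ramified}, that is, if no local degree of $f$ on $\bP^1$ is divisible by $p$, then $f$ can have one only if it is dynamically affine.

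Our principal result is the following.

\begin{mainth}\label{th:bound}
Let $K$ be an algebraically closed field of any characteristic, and let $f\in K(z)$ be separable, of degree $d>1$, and not dynamically affine. Then there is an integer $1\le\nu_f\le2d-2$ such that for every separable $g\in K(z)$,
\begin{gather}
 \sum_{a\in\bP^1}\max\bigl\{\ord_a[f^n=g]-\nu_f,\,0\bigr\}=O(d^{3n/4})\quad\text{as }n\to\infty.\label{eq:bound}
\end{gather}
For every separable $f$ of degree $d>1$ without semi-invariant forms, \eqref{eq:bound} holds with $\nu_f=1$, and for $g=\Id$ the implied constant then depends only on $d$.
\end{mainth}

Over $\Fpbar$ the hypothesis is necessary: for a separable dynamically affine $f$ and $g=\Id$, no choice of $\nu_f$ makes the sum $o(d^n)$ (Remark \ref{rem:sharp}).

The proof cuts an orbit of length $n$ into two halves and constructs an auxiliary polynomial, in the spirit of Stepanov's method \cite{Stepanov}. The obstruction to the argument is an invariant geometric structure of finite order. For $p=0$ such structures were classified by Casale \cite{Casale}, and our Lemma \ref{th:affine} is a counterpart of his theorem in any characteristic.

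\subsection{Counting and equidistribution without multiplicities}

\begin{mainth}\label{th:count}
Let $K$ be an algebraically closed field of characteristic $p>0$, and let $f\in K(z)$ be separable, of degree $d>1$, and not dynamically affine. Then there is a periodic sequence of rational numbers $\kappa_n\in[1/\nu_f,1]$ such that
\begin{gather*}
 \#\Fix(f^n)=\kappa_nd^n+O(d^{3n/4}).
\end{gather*}
In particular, $\kappa_n=1$ if $f$ has no semi-invariant forms. If $K$ is complete for a non-trivial non-archimedean absolute value and $f$ has no potentially good reductions, then moreover
\begin{gather*}
 \lim_{n\to\infty}\frac{1}{\#\Fix(f^n)}\sum_{a\in\Fix(f^n)}\delta_a=\mu_f\quad\text{weakly on }\sP^1.
\end{gather*}
\end{mainth}

Thus $f$ has $\kappa_nd^n/n+O(d^{3n/4}/n)$ cycles of exact period $n$. When $\kappa_n\equiv1$, the Artin--Mazur zeta function $\exp\sum_n\#\Fix(f^n)t^n/n$ is meromorphic and zero-free on $|t|<d^{-3/4}$, and its only pole there is a simple one at $1/d$. For example, for every odd $p$ and every $c\ne0,-2$, the $n$-th iterate of $z^2+c$ has $2^n+O(2^{3n/4})$ distinct fixed points, with an absolute implied constant. The factor $\kappa_n$ is needed in general: for $f(z)=zh(z)^p$, every fixed point of $f^n$ in $K^*$ has multiplicity at least $p$.

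\subsection{Rigidity of multipliers}

The {\itshape multiplier spectrum} of $f$ lists, for each $n$, the multipliers of the $d^n+1$ fixed points of $f^n$. McMullen \cite{McMullen} proved that over $\mathbb{C}$ it determines a non-Latt\`es map up to finitely many conjugacy classes. For $p>d$, Levy \cite{Levy} proved such finiteness outside a proper closed subset of the moduli space; see \cite{Zhang} for a recent result on generic maps. Levy suggested that McMullen's theorem should hold for tamely ramified maps. He also observed that the maps $cz+h(z)^p$, for which $dz$ is semi-invariant, form non-trivial families with constant spectrum. We show that semi-invariant forms are the only obstruction, with no condition on $p$ or on the ramification.

\begin{mainth}\label{th:rigid}
Let $K$ be an algebraically closed field of any characteristic, and let $d>1$. The separable $f\in K(z)$ of degree $d$ which have a given multiplier spectrum and no semi-invariant forms fall into finitely many conjugacy classes. In particular, so do the tamely ramified non-Latt\`es maps of degree $d$ with a given multiplier spectrum.
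\end{mainth}

The proof rests on Theorem \ref{th:bound} and is purely algebraic, also when $p=0$.

\subsection{Organization of the article}
Section \ref{sec:background} contains background and the basic properties of invariant structures. Section \ref{sec:key} contains two key lemmas, a classification and a zero estimate. Theorems \ref{th:bound}, \ref{th:count} and \ref{th:rigid} are proved in Sections \ref{sec:bound}, \ref{sec:count} and \ref{sec:rigid}.

\section{Background}\label{sec:background}

From now on, $f\in K(z)$ is separable of degree $d>1$. A {\itshape general} point of a curve is a closed point outside a suitable finite set. The letter $Q$ denotes a power of $p$, with $Q=1$ if $p=0$.

\subsection{Rational functions}

The ramification divisor of $f$ has degree $2d-2$, so for every finite $Z\subset\bP^1$,
\begin{gather}
 \#f^{-1}(Z)\ge d\cdot\#Z-(2d-2).\label{eq:RH}
\end{gather}
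If $f^{-1}(Z)\subset Z$, then $\#Z\le2$, and $f$ permutes $Z$ and is totally ramified there. By comparing degrees, $u\circ f=u$ only for constant $u\in K(z)$. There are infinitely many periodic points, since for every large prime $\ell$ each fixed point of $f$ has the same multiplicity for $f^\ell$ as for $f$.

The {\itshape Hasse derivatives} are defined by $h(z+t)=\sum_{i\ge0}D_ih(z)t^i$. They commute with each other, extend to separable algebraic functions, and satisfy $\deg D_ih\le(i+1)\deg h$.

We use B\'ezout's inequality \cite[Theorem 1]{Heintz}: for irreducible $V,W\subset\bA^N$, the degrees of the irreducible components of $V\cap W$ add up to at most $\deg V\cdot\deg W$. Suppose that a rational map $T$ has numerators and a common denominator of degree $\le\delta$, and is generically finite on $V$. It follows that the closure of $T(V)$ has degree $\le\delta^{\dim V}\deg V$.

\subsection{Dynamically affine maps and semi-invariant forms}

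\begin{lemma}\label{th:quotient}
Let $G$ be $\bG_a$, $\bG_m$ or an elliptic curve, with smooth completion $C$. Let $\pi:C\to\bP^1$ be a Galois cover whose group $\Gamma$ preserves $G$. If $\pi\circ F=f\circ\pi$ for an affine self-map $F$ of $G$, then $f$ is dynamically affine.
\end{lemma}

\begin{proof}
Each $\gamma\in\Gamma$ is affine, and $F\circ\gamma=\gamma'\circ F$ for some $\gamma'\in\Gamma$, which is a translation if $\gamma$ is. Dividing $G$ by the translations in $\Gamma$, we may assume that there are no non-trivial ones. It remains to find a common fixed point of $\Gamma$ in $G$, to serve as the origin. This is clear if $\Gamma$ is cyclic. Otherwise, by the list of automorphism groups of elliptic curves \cite[Appendix A]{AEC}, $G$ is supersingular, $p\in\{2,3\}$, and $\Gamma$ has a normal subgroup of order $p$. Fixed points of that subgroup differ by $p$-torsion points. So there is exactly one, and $\Gamma$ fixes it.
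\end{proof}

The cyclic cover in the next lemma is taken from Buium \cite[\S2]{Buium}.

\begin{lemma}\label{th:forms}
Suppose that $f$ has a semi-invariant form. Then there are a cyclic cover $\pi:C\to\bP^1$, of degree not divisible by $p$, and $F:C\to C$ with $\pi\circ F=f\circ\pi$, such that one of the following holds.
\begin{enumerate}
\item $C$ has genus one, and $f$ is a Latt\`es map.
\item $C=\bP^1$, and $F=cz+h^p$ or $F=z^eh^p$ with $c\in K$, $e\in\mathbb{Z}$, $h\in K(z)$. If $p=0$, this is to be read as $F=z^{\pm d}$.
\end{enumerate}
If $f$ is also tamely ramified, then $f$ is a Latt\`es map or is conjugate to $z^{\pm d}$ or $\pm T_d$, where $T_d(z+z^{-1})=z^d+z^{-d}$.
\end{lemma}

\begin{proof}
Choose $(\psi\circ f)(f')^k=c_0\psi$ with $k\ge1$ minimal. Then $\psi$ is not an $\ell$-th power for any prime $\ell\mid k$. Moreover $p\nmid k$, since otherwise $d\psi/\psi$ would be a non-zero invariant $1$-form. So $u^k=\psi(z)$ defines an irreducible cyclic cover $C$. With $c^k=c_0$, the map $F(z,u)=(f(z),cu/f'(z))$ lifts $f$, and $\eta=u\,dz$ satisfies $F^*\eta=c\eta$. The divisor of zeros $Z$ of $\eta$ then satisfies $Z\ge F^*Z$, so $Z=0$. Hence either $C$ has genus one and Lemma \ref{th:quotient} applies, or $C=\bP^1$ and, in a suitable coordinate, $\eta$ is proportional to $dz$ or $dz/z$. In the latter case $F'=c$ or $zF'/F=c$, which gives (2).

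If $f$ is tamely ramified, so is $F$, and in case (2) this leaves only $F=az^{\pm d}$. The Galois group acts faithfully on the line $K\,dz/z$. So it is trivial or, after scaling $z$, generated by $z\mapsto1/z$, and in the second case $a=\pm1$.
\end{proof}

\subsection{Invariant structures}

For $j\ge1$, let $\cG_j$ be the group of series $\sigma=s_1t+\dots+s_jt^j$ with $s_1\ne0$, under composition modulo $t^{j+1}$. A {\itshape frame} of order $j$ at a point $q$ of a smooth curve is the $j$-jet of a formal parametrization centered at $q$. In a local coordinate $z$ it is written
\begin{gather*}
 \theta(t)=z(q)+a_1t+\dots+a_jt^j,\qquad a_1\ne0.
\end{gather*}
The group $\cG_j$ acts on the right, simply transitively on the frames at $q$. A morphism $h$ unramified at $q$ sends $\theta$ to a frame $h\theta=h\circ\theta$ at $h(q)$.

A {\itshape structure of order $j$} for $f$ is an irreducible closed curve $\Sigma$ in the variety of frames of order $j$ on $\bP^1$, dominating $\bP^1$, such that for some $\sigma\in\cG_j$,
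\begin{gather*}
 \Phi(\theta):=f\theta\sigma^{-1}\in\Sigma\quad\text{for general }\theta\in\Sigma.
\end{gather*}
{\itshape We define $\nu_f\in\{1,2,\dots,\infty\}$ as the least $j$ for which $f$ has no structure of order $j$.}

\begin{lemma}\label{th:structure}
{\em (i)} If $\Sigma,\Sigma'$ are structures of order $j$ for $f$, then $\Sigma'=\Sigma u$ for some $u\in\cG_j$. The group $\Gamma=\{u\in\cG_j:\Sigma u=\Sigma\}$ acts simply transitively on the general fiber of $\Sigma\to\bP^1$.

{\em (ii)} If an iterate of $f$ has a structure of order $j$, then so does $f$.

{\em (iii)} $\nu_f=1$ if and only if $f$ has no semi-invariant forms.
\end{lemma}

\begin{proof}
(i) For general $z$, the map $\Phi$ sends the fiber $\Sigma_z$ injectively into $\Sigma_{f(z)}$, hence bijectively. The same holds for the map $\Phi'$ of $(\Sigma',\sigma')$. So $(\Phi,\Phi')$ permutes the irreducible components of $\Sigma\times_{\bP^1}\Sigma'$ which dominate $\bP^1$. Let $Z$ be one of them, with its reduced structure. Some iterate $\Psi=(\Phi,\Phi')^k$ maps $Z$ to itself, with degree $d^k$ since it covers $f^k$. The map $u(\theta,\theta')=\theta^{-1}\theta'\in\cG_j$ satisfies $u\circ\Psi=\sigma^ku\,\sigma'^{-k}$. If $u(Z)$ were a curve, comparing degrees would give $d^k=1$. So $u$ is constant on $Z$, and $\Sigma u=\Sigma'$. As this holds for every $Z$, the case $\Sigma'=\Sigma$ gives the second assertion.

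(ii) If $\Sigma$ is a structure for $f^k$, so is the closure of $f\Sigma$. By (i) it equals $\Sigma u$ for some $u$.

(iii) If $(\psi\circ f)(f')^k=c\psi$ with $k\ge1$, then the curve $\psi(z)a_1^k=1$ is preserved by $\theta\mapsto f\theta c^{-1/k}$. One of its components is periodic, and (ii) applies. Conversely, let $\Sigma$ be a structure of order $1$. By (i), $\Sigma/\Gamma\to\bP^1$ is purely inseparable, say of degree $Q$. For $k=Q\cdot\#\Gamma$, the function $a_1^{-k}$ on $\Sigma$ lies in $K(z)$, and $a_1^{-k}(dz)^k$ is semi-invariant.
\end{proof}

\subsection{The cover attached to a structure}\label{sec:cover}

Let $(\Sigma,\sigma)$ be a structure of order $j$, and let $Q$ be the degree of the purely inseparable map $\Sigma/\Gamma\to\bP^1$. Let $C$ be the smooth projective curve whose function field consists of the $Q$-th powers in $K(\Sigma)$. Then $\pi:C\to\bP^1$ is Galois with group $\Gamma$, and $\Phi$ induces a separable $F:C\to C$ of degree $d$ with $\pi\circ F=f\circ\pi$.

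A general $q\in C$ comes from exactly one frame in $\Sigma$, which lifts by $\pi$ to a frame $\theta_q$ at $q$. The $Q$-th powers of the coefficients $a_i$ of $\theta_q$ are rational functions of $q$. Writing $u_\gamma\in\cG_j$ for the element which induces the deck transformation $\gamma$, we have
\begin{gather}
 F^n\theta_q=\theta_{F^n(q)}\sigma^n,\qquad\theta_{\gamma(q)}=\gamma\,\theta_qu_\gamma.\label{eq:frames}
\end{gather}
Let $U\subset C$ be the set of points at which, in a local coordinate, all $a_i^Q$ are regular and $a_1\ne0$. It is cofinite and $\Gamma$-invariant. The frame $\theta_q$ is defined for every $q\in U$, and by specialization \eqref{eq:frames} holds whenever the frames in it are defined.

\section{Key lemmas}\label{sec:key}

\begin{lemma}\label{th:affine}
In the situation of Subsection \ref{sec:cover}, if $C$ has positive genus or if $j\ge2d-2$, then $f$ is dynamically affine. In particular, $\nu_f\le2d-2$ unless $f$ is dynamically affine.
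\end{lemma}

\begin{proof}
By the Riemann--Hurwitz formula for $F$, the genus of $C$ is at most one. If it is one, Lemma \ref{th:quotient} applies. So let $C=\bP^1$ and $j\ge2d-2$.

We claim that $F$ has no critical points in $U$. Otherwise, choose coordinates in the source and the target so that $0\in U$ is critical and $F(0)=0$. The function $H(x,y)=(F(x)-F(y))/(x-y)$ is regular at $(0,0)$, and $H(x,x)=F'(x)$. Let $Y$ be a component of $\{H=0\}$ through $(0,0)$. It is not vertical, not horizontal, and not the diagonal. For general $(x,y)\in Y$ we have $x\ne y$, and $F\theta_x=F\theta_y$ by \eqref{eq:frames}. Hence
\begin{gather*}
 H(\theta_x(t),\theta_y(t))\equiv0\pmod{t^{j+1}}.
\end{gather*}
Specializing to $(0,0)$ gives $\ord_0F'\ge j+1>2d-2$, which is impossible.

By the claim and \eqref{eq:frames}, $F(U)\subset U$. So $Z=C\setminus U$ satisfies $F^{-1}(Z)\subset Z$, and it is non-empty since it contains the critical points. If $\#Z=2$, then $U=\bG_m$ and $F=az^{\pm d}$, and Lemma \ref{th:quotient} applies. Otherwise we may assume $Z=\{\infty\}$. Then $F$ and all $a_i^Q$ are polynomials, and $a_1$ is constant. By \eqref{eq:frames}, $F'$ is the constant $s_1$.

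We show by induction on $i\le j$ that $a_i$ and $D_iF$ are constant. Let $i\ge2$. The coefficient of $t^i$ in $F\theta_z=\theta_{F(z)}\sigma$ gives
\begin{gather*}
 s_1^i\,a_i\circ F-s_1a_i=B,\quad\text{where }B=a_1^iD_iF+\text{const.}
\end{gather*}
It suffices to show that $a_i$ is constant. Suppose not. Since $\deg B<d$, the function $a_i$ is not a polynomial. Let $Q_1>1$ be the least power of $p$ such that $w=a_i^{Q_1}\in K[z]$. Then $w'\ne0$, and
\begin{gather}
 \alpha\,w\circ F-\beta w=B^{Q_1}\quad\text{for some }\alpha,\beta\in K^*.\label{eq:w}
\end{gather}
For $0<l<i$ we have $D_lB=a_1^iD_iD_lF=0$. So $B(z+t)\equiv B(z)$ modulo $t^i$, and $D_l(B^{Q_1})=0$ for $0<l\le i$. Apply $D_l$ to \eqref{eq:w} for $l=1,\dots,i-1$ in turn. At each step $\alpha s_1^l(D_lw)\circ F-\beta D_lw$ is constant, so $D_lw$ is constant. For $l=i$ we obtain
\begin{gather*}
 \alpha s_1^i(D_iw)\circ F-\beta D_iw=-\alpha w'D_iF+\text{const.}
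\end{gather*}
The right side has degree $<d$, so $D_iw$ is constant. Then so are $D_iF$ and $B$, and by \eqref{eq:w} so is $w$. This contradiction completes the induction.

Since $j\ge d$, the polynomial $F(z+t)-F(z)$ does not depend on $z$. So $F$ is affine on $U=\bG_a$, and Lemma \ref{th:quotient} applies.
\end{proof}

The next lemma says that $f^m$ satisfies no differential equation of a certain shape and of low degree.

\begin{lemma}\label{th:zero}
Suppose that $j=\nu_f<\infty$. There is $c_0>0$ such that for every $m\ge1$ and every non-zero $P\in K[x,y,w]$ of degree $\le c_0d^{m/2}$,
\begin{gather*}
 P\bigl(z,f^m(z),D_jf^m(z)\bigr)\not\equiv0.
\end{gather*}
If $j=1$, then $c_0$ depends only on $d$.
\end{lemma}

\begin{proof}
Identify $(x,y,y_1,\dots,y_j)\in\bA^{j+2}$ with the $j$-jet $x+t\mapsto y+\sum_iy_it^i$. Let $\cX_m$ be the closure of the set of $j$-jets of $f^m$. It is an irreducible curve, and a general hyperplane $y=y_0$ meets it at $d^m$ distinct values of $x$. So $\deg\cX_m\ge d^m$.

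Let $T(\iota)=f\circ\iota\circ f^{-1}$, where $f^{-1}$ is the local inverse sending $f(x)$ to $x$. This is a rational self-map of $\bA^{j+2}$, of a degree $\delta$ bounded in terms of $d$ and $j$. It is regular with finite fibers where neither $x$ nor $y$ is a pole or a critical point of $f$. Since $f$ commutes with $f^m$, the map $T$ sends $\cX_m$ dominantly to itself.

The $(j-1)$-jets of $f^m$ lie in an irreducible surface $S_m\subset\bA^{j+1}$ which dominates the $(x,y)$-plane and whose degree is at most a constant $C_1$ independent of $m$. Indeed, for $j=1$ take $S_m=\bA^2$. For $j\ge2$ take a structure $(\Sigma,\sigma)$ of order $j-1$, and let $S_m$ be the closure of the image of $\Sigma\times\Sigma$ under $(\theta,\theta')\mapsto\theta'\sigma^m\theta^{-1}$. The degree of this rational map is bounded independently of $m$.

Suppose that $P(x,y,y_j)$ vanishes on $\cX_m$. It does not vanish identically on $S_m\times\bA^1$, so it cuts out of this threefold an irreducible surface $S\supset\cX_m$ with $\deg S\le C_1\deg P$. We choose $c_0=1/(2\delta C_1)$, so that
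\begin{gather*}
 \delta^2(\deg S)^2<d^m.
\end{gather*}
The closure $S'$ of $T(S)$ is an irreducible surface of degree $\le\delta^2\deg S$ containing $\cX_m$. If $S'\ne S$, then $\cX_m$ is a component of $S\cap S'$, against B\'ezout's inequality. Hence $S$ is $T$-invariant. Moreover, $S$ dominates the $(x,y)$-plane. Otherwise it would lie over the graph of $f^m$, and $S\cap\{y=y_0\}$ would have at least $d^m$ components.

So, over a dense open subset of the plane, the fibers $S_{x,y}$ are non-empty, finite, and disjoint from $\{y_1=0\}$. Choose a periodic point $x_0$, say of period $k$, whose cycle avoids $\infty$ and the critical points, and such that the line $x=x_0$ meets this open subset. Regard invertible jets with source $x_0$ as frames, and let $\sigma_0\in\cG_j$ be the jet of $f^k$ at $x_0$. For general $y$, the map $T^k$ sends $S_{x_0,y}$ into $S_{x_0,f^k(y)}$ by $\theta\mapsto f^k\theta\sigma_0^{-1}$. Among the finitely many curves in $S\cap\{x=x_0\}$ which dominate the $y$-line, one is periodic under this map. It gives a structure of order $j$ for an iterate of $f$. By Lemma \ref{th:structure}(ii), this contradicts $j=\nu_f$.
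\end{proof}

\section{Proof of Theorem \ref{th:bound}}\label{sec:bound}

By Lemmas \ref{th:structure}(iii) and \ref{th:affine}, it suffices to prove \eqref{eq:bound}, with the stated uniformity, whenever $j=\nu_f<\infty$. If $j=1$ and $g=\Id$, all the constants below depend only on $d$. We write $n=m+r$, with $r$ to be chosen.

On each component of the plane curve $f^r(y)=g(x)$, the function $y$ is a separable algebraic function of $x$. Let $\cY_r\subset\bA^3$ be the curve traced by $(x,y,D_jy)$. By the chain rule, $D_jy$ is a polynomial, independent of $r$, in
\begin{gather*}
 1/(f^r)'(y),\quad(D_if^r)(y),\quad(D_ig)(x)\qquad(1\le i\le j).
\end{gather*}
Summed over the components, $x$ has degree $d^r$ and $y$ has degree $\deg g$. So each of these functions has degree $O(d^r)$, and $\deg\cY_r\le C_2d^r$.

By B\'ezout's inequality, vanishing on $\cY_r$ imposes at most $(\Delta+1)\deg\cY_r$ linear conditions on the polynomials of degree $\le\Delta$, which form a space of dimension $\binom{\Delta+3}{3}$. Hence some non-zero $P$ of degree $\le C_3d^{r/2}$ vanishes on $\cY_r$. For large $n$, take $r=\lfloor n/2\rfloor-r_0$, with a constant $r_0$ so large that $C_3d^{r/2}\le c_0d^{m/2}$. By Lemma \ref{th:zero},
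\begin{gather*}
 R:=P(z,f^m,D_jf^m)\not\equiv0,\qquad\deg R=O(d^{r/2}d^m)=O(d^{3n/4}).
\end{gather*}

Let $a$ be a root of $f^n=g$ of multiplicity $e>j$. Suppose first that $f^m(a)$ is not a critical point of $f^r$, and that $a\ne\infty$ and $f^m(a)\ne\infty$. There is a unique $\eta\in K[[z-a]]$ with $\eta(a)=f^m(a)$ and $f^r\circ\eta=g$, and it satisfies $\ord_a(f^m-\eta)=e$. Hence $\ord_a(D_jf^m-D_j\eta)\ge e-j$. Since $P(z,\eta,D_j\eta)=0$, we get
\begin{gather*}
 \ord_aR\ge e-j.
\end{gather*}
So these roots contribute at most $\deg R$ to \eqref{eq:bound}. To remove the condition at $\infty$, we carry out the argument in three projective coordinates with distinct points at infinity, using the same $r_0$. In at least one of them, both $a$ and $f^m(a)$ are finite.

Suppose next that $f^m(a)$ is a critical point of $f^r$. Then $a$ is critical for $f^n$, and hence for $g$, as $e\ge2$. So $a$ lies in a fixed finite set, which is empty if $g=\Id$. The orbit of $a$ meets the critical set of $f$ at a time $\ge m$. For large $n$, this is possible only if it does so at infinitely many times. Then, again for large $n$, the local degree of $f^n$ at $a$ exceeds $\deg g$, and so $e\le\deg g$. These roots contribute $O(1)$. \qed

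\begin{remark}\label{rem:sharp}
Let $K=\Fpbar$, and let the separable map $f$ be induced by an affine map $F$ through $\pi:G\to G/\Gamma$. Fix $\nu$, and put $j=2\nu\cdot\#\Gamma$. At each of its fixed points, $F^n$ is conjugate by a translation to the $n$-th iterate of the linear part of $F$. Since $\cG_j(\Fpbar)$ is a torsion group, for suitably divisible $n$ all fixed points of $F^n$ in $G$ have multiplicity $>j$. Their total multiplicity is $(1+o(1))d^n$. At each such point $q$,
\begin{gather*}
 \deg_q\pi\cdot\ord_{\pi(q)}[f^n=\Id]\ge\ord_q[F^n=\Id].
\end{gather*}
For these $n$, the sum in \eqref{eq:bound}, with $g=\Id$ and $\nu$ in place of $\nu_f$, is therefore at least $(1+o(1))d^n/(2\#\Gamma)$.
\end{remark}

\section{Proof of Theorem \ref{th:count}}\label{sec:count}

If $\nu=\nu_f$ equals $1$, both assertions follow from \eqref{eq:bound} and \eqref{eq:equi}. Let $\nu\ge2$, and apply Subsection \ref{sec:cover} to a structure of order $\nu-1$. By Lemma \ref{th:affine}, $C=\bP^1$. The map $\pi$ sends a structure for $F$ to one for $f$, so $\nu_F\le\nu$. By Section \ref{sec:bound}, for every $\gamma\in\Gamma$,
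\begin{gather}
 \sum_{q\in C}\max\{\ord_q[F^n=\gamma]-\nu,0\}=O(d^{3n/4}).\label{eq:upstairs}
\end{gather}

Let $e_{\gamma,n}$ be the order of vanishing of $(u_\gamma\sigma^n)(t)-t$ if $u_\gamma\sigma^n$ is not the identity of $\cG_{\nu-1}$, and let $e_{\gamma,n}=\nu$ otherwise. If $q\in U$ and $F^n(q)=\gamma(q)$, then \eqref{eq:frames} gives $\gamma^{-1}F^n\theta_q=\theta_qu_\gamma\sigma^n$, so
\begin{gather*}
 \min\{\ord_q[F^n=\gamma],\nu\}=e_{\gamma,n}.
\end{gather*}
Every root of $F^n=\gamma$ lies over a fixed point of $f^n$. Conversely, if $a\in\Fix(f^n)$ is not a branch point of $\pi$, then each of the $\#\Gamma$ points over $a$ is a root of $F^n=\gamma$ for exactly one $\gamma$. Together with \eqref{eq:upstairs}, this shows that
\begin{gather}
 \sum_{a\in\Fix(f^n)}\delta_a-\frac1{\#\Gamma}\sum_{\gamma\in\Gamma}\frac{\pi_*[F^n=\gamma]}{e_{\gamma,n}}\label{eq:difference}
\end{gather}
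has total variation $O(d^{3n/4})$. The counting formula follows, with
\begin{gather*}
 \kappa_n=\frac1{\#\Gamma}\sum_{\gamma\in\Gamma}\frac1{e_{\gamma,n}}.
\end{gather*}
If the linear coefficient of $\sigma$ is a root of unity, then $\sigma$ has finite order because $p>0$, and each $e_{\gamma,n}$ is periodic in $n$. Otherwise $e_{\gamma,n}=1$ for all $n\ge1$, since $u_\gamma$ has finite order.

In the setting of the last assertion, $\rho=\pi^*\mu_f/\#\Gamma$ is a probability measure without atoms, and $F^*\rho=d\cdot\rho$. These properties force $\rho=\mu_F$ \cite[Th\'eor\`eme A]{FR}. So $F$ has no potentially good reductions, and $\pi_*\mu_F=\mu_f$. It remains to apply \eqref{eq:equi} to each pair $(F,\gamma)$ in \eqref{eq:difference}. \qed

\section{Proof of Theorem \ref{th:rigid}}\label{sec:rigid}

The second assertion follows from the first and Lemma \ref{th:forms}. We reduce the first to the following.

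\begin{proposition}\label{th:descent}
Let $\Bbbk\subset L$ be algebraically closed fields, with $L$ of transcendence degree one over $\Bbbk$. Let $f\in L(z)$ be separable of degree $d>1$ and have no semi-invariant forms. If all multipliers of $f$ lie in $\Bbbk$, then $f$ is conjugate to an element of $\Bbbk(z)$.
\end{proposition}

Suppose that infinitely many conjugacy classes as in the theorem share a spectrum. Each class has dimension three, since the stabilizer of a map permutes the finite sets $\Fix(f^n)$ and so is finite. Hence the Zariski closure of their union, in the space of maps of degree $d$, has a component $W$ of dimension $\ge4$. The symmetric functions of the multipliers are regular \cite[\S4.5]{Silverman}, so they are constant on $W$.

The generic point of $W$ is thus a separable map over $\overline{K(W)}$ with multipliers in $K$. It has no semi-invariant forms, since one would specialize to a dense open subset of $W$. It is not conjugate to a map over $K$, since $\dim W\ge4$. Let $L$ be an algebraically closed field between $K$ and $\overline{K(W)}$ over which some conjugate is defined, of least transcendence degree. Choose an algebraically closed $\Bbbk$ between $K$ and $L$ over which $L$ has transcendence degree one. Then Proposition \ref{th:descent} contradicts the choice of $L$.

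The rest of this section proves the proposition.

\subsection{Normalization}

By Theorem \ref{th:bound}, $f^n$ has $(1-o(1))d^n$ simple fixed points. Conjugate $f$ so that three simple fixed points of some iterate lie in $\Bbbk$, and scale one coefficient of $f$ to $1$. Suppose that the coefficients generate a field $M\ne\Bbbk$ over $\Bbbk$. We shall derive a contradiction.

Let $t$ be a separating variable of $M/\Bbbk$, and let $L_0$ be the separable closure of $M$ in $L$. It contains every finite simple fixed point of every $f^n$. Extend $\partial_0=d/dt$ to $L_0(z)$ by $\partial_0z=0$. Then $v:=\partial_0f\ne0$. If $p=0$, then $L=L_0$. If $p>0$, then $L$ is the union of the fields $L_s=L_0^{1/p^s}$. For $s\ge1$, the derivation $\partial_s=d/d(t^{1/p^s})$ of $L_s(z)$ satisfies $\partial_s^p=0$ and has kernel $L_{s-1}(z)$. In particular $\partial_sf=0$.

We first note that
\begin{gather}
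 v\ne\xi\circ f-f'\xi\quad\text{for every }\xi\in L(z).\label{eq:nontrivial}
\end{gather}
Indeed, $v$ is a regular section of $f^*T\bP^1$. If equality held, the polar divisor $Z$ of the vector field $\xi$ would satisfy $f^*Z\le Z$, so $\xi$ would be regular. By induction, $\partial_0f^n=\xi\circ f^n-(f^n)'\xi$. The left side vanishes at the fixed points of $f^n$ in $\Bbbk$, so $\xi$ would vanish at the three chosen points. Then $\xi=0$ and $v=0$.

For $\phi\in L(z)^*$, put $\phi_n=\prod_{i<n}\phi\circ f^i$. We call $\phi$ {\itshape steady} if $\phi_n(a)\in\Bbbk$ for all $n$ and all $a\in\Fix(f^n)$ outside a finite set independent of $n$. By assumption, $f'$ is steady. Steadiness is preserved under multiplication by a {\itshape coboundary} $\psi\circ f/\psi$, and $h$ is steady if $h^p$ is. Below we discard without mention the finitely many cycles which meet $\infty$, a critical point, or a zero or pole of $\phi$.

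\subsection{From periodic points to identities}

\begin{lemma}\label{th:pade}
Let $e_m$ and the entries of $X_m=(X_{m,1},\dots,X_{m,\ell})$, $\ell\ge0$, be elements of $L(z)$ of degree $O(d^m)$. Suppose that for every $r\ge1$ there are $U_r,V_r\in L(y)[X]$, of degree $\le3$ in $X$, with the following property. As $m\to\infty$, there are $(1-o(1))d^{m+r}$ distinct points $a\in\Fix(f^{m+r})$ such that
\begin{gather*}
 U_r\ne0\quad\text{and}\quad U_r\cdot e_m(a)=V_r\qquad\text{at }(y,X)=(f^m(a),X_m(a)),
\end{gather*}
all terms being finite. Then there are $A,B\in L[x,y,X]$, not both zero, such that for all large $m$,
\begin{gather*}
 A(z,f^m,X_m)+B(z,f^m,X_m)\,e_m\equiv0.
\end{gather*}
\end{lemma}

\begin{proof}
Fix $\Delta$ with $\binom{\Delta+3+\ell}{\ell}\le\frac54\binom{\Delta+\ell}{\ell}$. Through $x=f^r(y)$, the field $L(y)$ is a vector space of dimension $d^r$ over $L(x)$. Consider the pairs $A,B\in L(x)[y,X]$ of degree $\le\frac23d^r$ in $y$ and $\le\Delta$ in $X$. They form a space of dimension $\ge\frac43d^r\binom{\Delta+\ell}{\ell}$ over $L(x)$. The equation $AU_r+BV_r=0$ in $L(y)[X]$ imposes at most $d^r\binom{\Delta+3+\ell}{\ell}$ linear conditions. So it has a non-zero solution, which we may take to be polynomial in $x$.

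The function $A(z,f^m,X_m)+B(z,f^m,X_m)e_m$ vanishes at all the given points $a$. Its degree is at most $O_r(1)+(\frac23d^r+C)d^m$, where $C$ does not depend on $r$. Fix $r$ with $C<d^r/6$. Then for large $m$ the function has more zeros than its degree.
\end{proof}

\begin{lemma}\label{th:sep}
Every steady $\phi$ is the product of a coboundary and an element of $L_0(z)$.
\end{lemma}

\begin{proof}
Let $p>0$ and $\phi\in L_s(z)$ with $s\ge1$. It suffices to lower $s$ by one. Put $\partial=\partial_s$, $\varepsilon=\partial\phi/\phi$, and $e_n=\partial\phi_n/\phi_n=\sum_{i<n}\varepsilon\circ f^i$. At a simple fixed point $a$ of $f^n$ we have $\partial a=0$, so $e_n(a)=0$. Thus Lemma \ref{th:pade} applies with $\ell=0$, $U_r=1$ and $V_r=-e_r(y)$.

A non-zero polynomial in $(x,y)$ vanishes on only finitely many of the graphs $y=f^m(x)$. So $B\ne0$, and $W=-A/B$ satisfies $W(x,f(y))=W(x,y)+\varepsilon(y)$. Specializing $x$, we get $\varepsilon=w\circ f-w$ with $w\in L(z)=L\otimes_{L_s}L_s(z)$. Applying an $L_s$-linear retraction $L\to L_s$, we may take $w\in L_s(z)$. Subtracting a constant, we may also assume $w(z_0)=0$ for some $z_0\in\Bbbk$.

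Put $J(u)=\partial^{p-1}u+u^p$. By Jacobson's formula $(\partial-u)^p=-J(u)$, an element $u\in L_s(z)$ has the form $\partial\psi/\psi$ if and only if $J(u)=0$ (cf.\ \cite[\S7]{Katz}). Hence $J(w)\circ f-J(w)=J(\varepsilon)=0$. So $J(w)$ is constant, and it is zero because it vanishes at $z_0$. Thus $w=\partial\psi/\psi$. Then $\phi\psi/(\psi\circ f)$ is killed by $\partial$, and so lies in $L_{s-1}(z)$.
\end{proof}

The following is the main step. Its treatment of difference rings follows Karr \cite{Karr}.

\begin{lemma}\label{th:main}
If $\phi\in L_0(z)$ is steady, then $d\phi/\phi=f^*\eta-\eta$ for some rational $1$-form $\eta$ over $L$.
\end{lemma}

\begin{proof}
Put $\partial=\partial_0$, $\alpha=\phi'/\phi$, $\varepsilon=\partial\phi/\phi$, and
\begin{gather*}
 \lambda_n=(f^n)',\quad b_n=\partial f^n/\lambda_n,\quad c_n=\phi_n'/\phi_n,\quad e_n=\partial\phi_n/\phi_n.
\end{gather*}
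These functions have degree $O(d^n)$. Let $n=m+r$, write $(\lambda,b,c)$ for $(\lambda_m,b_m,c_m)$, and evaluate the functions with index $r$ at $y=f^m(z)$. The chain rule gives
\begin{gather}
\begin{aligned}
 \lambda_n&=\lambda_r\lambda,&\qquad b_n&=b+b_r/\lambda,\\
 c_n&=c+c_r\lambda,&\qquad e_n&=e_m+e_r+c_r\lambda b.
\end{aligned}\label{eq:chain}
\end{gather}
At a simple fixed point $a$ of $f^n$, apply $\partial$ to $f^n(a)=a$ and to $\phi_n(a)\in\Bbbk$. We get $(1-\lambda_n)\partial a=\lambda_nb_n$ and $e_n+c_n\partial a=0$. Eliminating $\partial a$,
\begin{gather*}
 (1-\lambda_r\lambda)(e_m+e_r+c_r\lambda b)+\lambda_r(\lambda b+b_r)(c+c_r\lambda)=0\quad\text{at }a.
\end{gather*}
So Lemma \ref{th:pade} applies with $X_m=(\lambda_m,b_m,c_m)$ and $U_r=1-\lambda_r\lambda$. Let $A,B$ be the resulting polynomials.

From now on $\lambda,b,c$ are indeterminates, of weights $1,-1,1$. On the rings
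\begin{gather*}
 R_0=L(x,y)[\lambda,\lambda^{-1}]\ \subset\ R_1=R_0[b]\ \subset\ R_2=R_1[c],
\end{gather*}
define an injective, weight-preserving $L(x)$-algebra endomorphism $\tau$ by
\begin{gather*}
 \tau y=f(y),\quad\tau\lambda=f'(y)\lambda,\quad\tau b=b+\frac{v(y)}{f'(y)\lambda},\quad\tau c=c+\alpha(y)\lambda.
\end{gather*}
By \eqref{eq:chain}, $\tau$ expresses the passage from $m$ to $m+1$. It commutes with the Hasse derivatives in $b$ and in $c$.

Call $R_i$ {\itshape simple} if its only ideals $I$ with $\tau I\subset I$ are $0$ and $R_i$. In that case the $\tau$-invariant elements of its fraction field lie in $L(x)$. Indeed, a non-zero invariant lies in $R_i$, since its ideal of denominators is stable. It is a unit, since it generates a stable ideal. So it equals $u\lambda^k$ with $u\in L(x,y)$. Specializing $x$ yields an invariant form $u(dy)^k$, so $k=0$, and then $u\in L(x)$.

Suppose that the lemma fails. We claim that $R_0,R_1,R_2$ are simple. In a non-zero stable ideal of $R_0$, take a non-zero element $P$ with the fewest terms, normalized to have constant term $1$. Then $\tau P-P$ has fewer terms, so $\tau P=P$. As $f$ has no semi-invariant forms, $P=1$.

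Now let $(R,X)$ be $(R_0,b)$ or $(R_1,c)$. Suppose that $R$ is simple and that $R[X]$ has a non-zero proper stable ideal. The leading coefficients of its elements of least degree form, with $0$, a stable ideal of $R$. So one of these elements is monic, and it is then invariant and of positive degree.

Choose an invariant $P\in R[X]$ of least positive degree in $X$, and homogeneous for the weight. Its Hasse derivatives in $X$ of positive order are invariants of lower degree, so they lie in $L(x)$. Their weights are distinct, so only one of them is non-zero. Hence, up to a factor in $L(x)$, we have $P=X^Q+P_0$, with $P_0\in R$ and $Q$ a power of $p$. If $X=c$, the Hasse derivatives of $P_0$ in $b$ of positive order are invariants in $R_1$ of positive weight, so they vanish. In both cases, then, $P_0=w\lambda^{\mp Q}$ with $w\in L(x,y)$. After specializing $x$, the invariance of $P$ reads
\begin{gather*}
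 v^Q=(f')^Qw-w\circ f\quad(X=b),\qquad\alpha^Q=w-(f')^Q\,w\circ f\quad(X=c),
\end{gather*}
with $w\in L(y)$. If $Q>1$, differentiating in $y$ shows that $w'(dy)^{1\mp Q}$ is invariant. So $w'=0$, and we can take $p$-th roots of the equation. We may therefore assume $Q=1$. Now the first equation contradicts \eqref{eq:nontrivial}, and the second is the assertion of the lemma. The claim follows.

The elements of $R_2$ which vanish at $(z,f^m,\lambda_m,b_m,c_m)$ for all large $m$ form a proper stable ideal, which must be zero. Hence $B\ne0$, and by \eqref{eq:chain}, $W=-A/B$ satisfies
\begin{gather*}
 \tau W=W+\varepsilon(y)+\alpha(y)\lambda b.
\end{gather*}
Take partial derivatives in $b$ and in $c$. We find that $W_b-c$ and $W_c$ are invariant, so they lie in $L(x)$. Then $W_{bc}=1$ and $W_{cb}=0$, which is absurd.
\end{proof}

\subsection{End of the proof of Proposition \ref{th:descent}}

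It suffices to find an integer $N\ge1$ and a divisor $D$ on $\bP^1$ such that
\begin{gather}
 N\dv(f')=f^*D-D.\label{eq:torsion}
\end{gather}
For then $\deg D=0$, so $D=\dv\psi$, and $(dz)^N/\psi$ is a semi-invariant form, contrary to the assumption.

If $p=0$, apply Lemma \ref{th:main} to $\phi=f'$ and take residues. This gives $\dv(f')=f^*D-D$, where $D$ has coefficients in $L$. Applying a $\bQ$-linear retraction $L\to\bQ$ and clearing denominators gives \eqref{eq:torsion}.

Let $p>0$. The Cartier operator $\mathcal{C}$ on rational $1$-forms is additive, commutes with $f^*$, and fixes exactly the forms $d\psi/\psi$ (cf.\ \cite[\S7]{Katz}). So in Lemma \ref{th:main} the form $\mathcal{C}\eta-\eta$ is invariant, and hence zero. Thus $\eta=d\psi/\psi$, and $\phi\psi/(\psi\circ f)$ is a $p$-th power in $L(z)$. Together with Lemma \ref{th:sep}, this shows that every steady function is a coboundary times the $p$-th power of a steady function. Starting from $f'$ and repeating, we obtain for every $s\ge1$ a divisor $D^{(s)}$ with
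\begin{gather*}
 \dv(f')\equiv f^*D^{(s)}-D^{(s)}\pmod{p^s}.
\end{gather*}

Let $E$ be the union of the critical set of $f$ and the support of $\dv(f')$. By \eqref{eq:RH}, the finite sets $Z$ with $f^{-1}(Z)\subset Z\cup E$ have bounded cardinality. They are closed under unions, so there is a largest one, $Z_0$. By the congruence, the support of $D^{(s)}$ modulo $p^s$ is such a set. So we may take $D^{(s)}$ in the group $\Div(Z_0)$ of divisors supported on $Z_0$. The class of $\dv(f')$ in the finitely generated abelian group
\begin{gather*}
 \Div(Z_0\cup E)\big/(f^*-1)\Div(Z_0)
\end{gather*}
is then divisible by every power of $p$. It is therefore torsion, which is \eqref{eq:torsion}. \qed

\begin{remark}
We do not know the optimal exponent in Theorem \ref{th:count}. The theorem does not decide whether the zeta function of a separable map over $\Fpbar$ is always transcendental, as it is for dynamically affine maps \cite{Bridy}. That question depends on finer properties of the error term.
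\end{remark}

\end{document}
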